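\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem~\ref{thm:dim}}
\newtheorem*{thmB}{Proposition~\ref{prop:order} and Theorem~\ref{thm:K0}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fU}{\mathfrak{U}}
\newcommand{\Ud}{\dot{\mathcal{U}}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\F}{\mathsf{F}}
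\newcommand{\K}{\mathsf{K}}
\newcommand{\emp}{\varnothing}
\newcommand{\pp}[1]{(\!(#1)\!)}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Bas}{Bas}
\DeclareMathOperator{\cone}{Cone}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spe}{sp}

\title[A categorification of the Drinfeld--Jimbo quantum group]{Formal weights, uniform diagrams and a categorification of the Drinfeld--Jimbo quantum group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every symmetrizable Kac--Moody algebra $\g$ we construct an idempotent complete monoidal triangulated category whose Grothendieck ring is the quantum group $U_q(\g)$ over $\bZ\pp{q}$, with its Cartan generators and without weight idempotents. The category specializes at every integral weight to the 2-category of Khovanov--Lauda and Rouquier. One of its quotients categorifies the universal Verma module.
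\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The problem of lifting quantum groups to categories goes back to Crane and Frenkel~\cite{CF} and has shaped much of higher representation theory. The known solutions in Kac--Moody generality lift the two nilpotent halves of the quantum group, or its idempotented form. In this paper we categorify the Drinfeld--Jimbo algebra $U_q(\g)$ itself. We do so by regarding the weight as a formal parameter, as is done in the categorification of Verma modules.

\subsection{State of the art}

\subsubsection{The idempotented quantum group}
Khovanov--Lauda~\cite{KL1,KL2} and Rouquier~\cite{R1,R2} categorified the halves $U_q^\pm(\g)$ by projective modules over KLR algebras. Lauda~\cite{La} for $\mathfrak{sl}_2$, and Khovanov--Lauda~\cite{KL3} and Rouquier~\cite{R1} in general, glued the halves into a 2-category $\Ud$. Brundan~\cite{Br} proved that the two definitions agree, and Webster~\cite{We} proved the nondegeneracy conjecture of~\cite{KL3} in all types. It follows that $\Ud$ categorifies Lusztig's algebra $\dot U$.

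In $\dot U$ the Cartan generators are replaced by idempotents $1_\mu$, one for each weight, and the commutator of $E_i$ and $F_i$ becomes a quantum integer. Accordingly, the categorical commutator relation changes its shape with $\mu$. Both the number of summands and the side on which they appear depend on the weight.

\subsubsection{The Cartan generators}
We consider the problem of finding an idempotent complete monoidal triangulated category with Grothendieck ring $U_q(\g)$. There are two difficulties. First, the right-hand side of
\[
E_iF_i-F_iE_i=\frac{K_i-K_i^{-1}}{q_i-q_i^{-1}}
\]
has a denominator and a sign, so that it does not describe a decomposition into finitely many summands. Second, although $U_q(\g)$ embeds in $\prod_\mu\dot U1_\mu$, the corresponding product of categories is of no direct use, since every $1_\mu$ is a summand of its unit object.

Several partial answers are known. In types ADE, Qin~\cite{Qin} obtained the quantum group as a quotient of a Grothendieck ring of perverse sheaves on cyclic quiver varieties, and Fang--Lan--Xiao~\cite{FLX} gave a sheaf-theoretic version of Bridgeland's Hall algebra~\cite{Bri}. Khovanov~\cite{Kh} recently categorified the integral form of the Cartan subalgebra of quantum $\mathfrak{sl}_2$. Qunell~\cite{Qu} used infinite direct sums to categorify quantum boson algebras, where the commutator has only one term. We know of no earlier solution for general symmetrizable $\g$.

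\subsubsection{Verma categorification: formal weights}
Naisse and Vaz~\cite{NV1,NV2} categorified Verma modules by making the highest weight $\lambda$ into an extra grading. Lacabanne, Naisse and Vaz~\cite{LNV} extended this to tensor products of a Verma module with integrable modules. In~\cite[\S4.1]{LNV} the cone of $\F\E\to\E\F$ consists of two infinite sums of copies of the identity functor, one shifted by $\lambda$ and the other by $\lambda^{-1}$. An integral highest weight is recovered by a differential, which joins the two sums by a map with finite cone.

This is the idea that we use. It replaces a family of finite relations, indexed by the weight, by a single infinite relation in which the weight enters only through a grading and a differential. We apply it to the quantum group instead of a module.

\subsection{The work in this paper}

Fix a field $\Bbbk$ and write $\bA=\bZ\pp{q}$. Let $U_\bA$ be the quantum group over $\bA$ (see \S\ref{sec:qg}). As in~\cite{LNV}, denominators are expanded as Laurent series.

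\subsubsection{Uniform morphisms (Section~\ref{sec:uniform})}
We call a family of 2-morphisms of $\Ud$, indexed by all weights, \emph{uniform} if it is given by one diagrammatic formula that avoids one of the two caps and uses bubbles of one orientation only. Its degree is an affine function of the weight, and the linear part of this function is the grading that lifts the Cartan generators. Uniform families form an additive monoidal category $\cA$ with objects $\E_i$, $\F_i$ and $\K_h$.

The category $\cA$ contains \emph{commutator complexes} $C_{ij}$, where
\[
C_{ii}=\Bigl(\ \bigoplus_{p\geq0}q_i^{2p+1}\K_i\longrightarrow \F_i\E_i\oplus\bigoplus_{r\geq0}q_i^{2r+1}\K_i^{-1}\longrightarrow \E_i\F_i\ \Bigr).
\]
The two infinite sums are joined by a Toeplitz matrix of bubbles, which is a universal version of the differential of~\cite{LNV}. The complex is contractible at each weight, but the contraction is not uniform.

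Call a word in the $\E_i$ and $\F_i$ \emph{ordered} if all its letters $\F$ precede all its letters $\E$. Our main technical result computes the uniform morphisms out of an ordered word. In the statement, $W$ is the bilinear form of~\cite{KL3} with the weight kept formal, and $\pi_S$ is the Hilbert series of a polynomial ring of bubbles.

\begin{thmA}
Let $w_0$ be an ordered word and $S$ a finite pointed set of weights. Then $\dim_S(w_0,w)=W(w_0,w)\,\pi_S$ for every word $w$. Moreover, the complex $\Hom_S(w_0,vC_{ij}v')$ is exact for all words $v,v'$.
\end{thmA}

\subsubsection{The categorification theorem (Section~\ref{sec:cat})}
We define $\fU$ as the idempotent completion of the quotient of $K^b(\cA)$ by the tensor ideal generated by the $C_{ij}$. Let $\cN\subset\cA$ be the additive subcategory spanned by ordered words and Cartan objects, and let $\cN^\natural$ be its idempotent completion.

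\begin{thmB}
The monoidal triangulated category $\fU$ is equivalent to $K^b(\cN^\natural)$. There is an isomorphism of $\bA$-algebras
\[
U_\bA\cong K_0(\fU),\qquad E_i\mapsto[\E_i],\quad F_i\mapsto[\F_i],\quad K_h\mapsto[\K_h].
\]
\end{thmB}

Here $K_0$ is the ordinary Grothendieck group, with no completion and no further relation. The two categories of projective modules over KLR algebras embed fully faithfully in $\fU$. The indecomposable objects of $\cN^\natural$ give a basis of $U_\bA$ adapted to its triangular decomposition.

\subsubsection{Specializations and Verma modules (Section~\ref{sec:variants})}
For each weight $\mu$ we obtain a functor from $\fU$ to a homotopy category of $\Ud1_\mu$, which lifts $u\mapsto u1_\mu$. We also show that a quotient of $\fU$ categorifies the universal Verma module.

\subsubsection{Appendix}
The manipulations of diagrams are collected in Appendix~\ref{app:comp}, and the general facts on additive and triangulated categories in Appendix~\ref{app:tool}.

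\subsection{Possible future directions}

\subsubsection{Lusztig's integral form}
The form of $U_q(\g)$ over $\bZ[q^{\pm1}]$ is the Grothendieck ring of a dense subcategory of $\fU$ (Remark~\ref{rem:integral}). We do not obtain an idempotent complete categorification of that form.

\subsubsection{The coproduct}
Crane and Frenkel ask for a Hopf category, and we treat only the algebra structure. Since $\K_i$ is an object of $\fU$, the coproducts of $E_i$ and $F_i$ have evident candidate lifts. A first test would be an action of $\fU$ on the dg-enhanced KLRW algebras of~\cite{LNV}.

\section{The quantum group and its idempotented categorification}

\subsection{The quantum group}\label{sec:qg}

Let $(a_{ij})_{i,j\in I}$ be a generalized Cartan matrix of finite size, and fix positive integers $d_i$ such that $(d_ia_{ij})$ is symmetric. Let $X$ and $Y$ be dual lattices. Choose linearly independent simple roots $\alpha_i\in X$ and linearly independent simple coroots $h_i\in Y$ with $\langle h_i,\alpha_j\rangle=a_{ij}$. We write
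\[
\mu_i=\langle h_i,\mu\rangle,\qquad q_i=q^{d_i},\qquad Y_+=\sum_i\bN\, d_ih_i .
\]

The quantum group $U$ is the $\bQ(q)$-algebra generated by $E_i$, $F_i$ and $K_h$ for $h\in Y$. The relations say that $h\mapsto K_h$ is a homomorphism $Y\to U^\times$, that the $E_i$ and the $F_i$ satisfy the quantum Serre relations, and that
\begin{gather}
K_hE_i=q^{\langle h,\alpha_i\rangle}E_iK_h,\qquad K_hF_i=q^{-\langle h,\alpha_i\rangle}F_iK_h,\label{eq:KE}\\
E_iF_j-F_jE_i=\delta_{ij}\frac{K_i-K_i^{-1}}{q_i-q_i^{-1}},\qquad K_i:=K_{d_ih_i}.\label{eq:EF}
\end{gather}
Multiplication gives an isomorphism $U^-\otimes U^+\otimes\bQ(q)[Y]\cong U$, see~\cite{Lu}.

Let $U^\pm_\bZ$ be the $\bZ[q^{\pm1}]$-algebras generated by the divided powers. Let $U_\bA$ be the $\bA$-subalgebra of $\bQ\pp{q}\otimes_{\bQ(q)}U$ generated by $U_\bZ^\pm$ and the $K_h$. For $a\in\bZ$ we put
\begin{equation}\label{eq:Ka}
[K_i;a]:=\frac{q_i^aK_i-q_i^{-a}K_i^{-1}}{q_i-q_i^{-1}}=\sum_{r\geq0}q_i^{2r+1}\bigl(q_i^{-a}K_i^{-1}-q_i^aK_i\bigr)\in\bA[Y].
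\end{equation}

\subsection{The 2-category of Khovanov--Lauda and Rouquier}

Fix any admissible choice of homogeneous KLR polynomials $Q_{ij}$ over $\Bbbk$. We use the cyclic version $\Ud$ of the 2-category from~\cite{BHLW}, which is isomorphic to Rouquier's by~\cite{BHLW,Br}. The signs written $\pm$ below depend on conventions. They do not depend on the weight and play no role.

\subsubsection{Generators}
A \emph{word} is a finite sequence $w$ of letters $\E_i$ and $\F_i$, which have weights $\alpha_i$ and $-\alpha_i$. The empty word is $\emp$. We write $\Hom_\mu(v,w)$ for the graded space of 2-morphisms $v1_\mu\to w1_\mu$, so that $\mu$ labels the rightmost region. Horizontal composition is written as juxtaposition and vertical composition as $\circ$. A word also denotes its identity 2-morphism.

The generators, with their degrees in $\Hom_\mu$, are
\begin{align*}
x&:\F_i\to\F_i, &&2d_i, & \tau&:\F_i\F_j\to\F_j\F_i, &&-d_ia_{ij},\\
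\eta_i&:\emp\to\E_i\F_i, &&d_i(1-\mu_i), & \varepsilon_i&:\F_i\E_i\to\emp, &&d_i(1+\mu_i),\\
\zeta_i&:\emp\to\F_i\E_i, &&d_i(1+\mu_i), & \xi_i&:\E_i\F_i\to\emp, &&d_i(1-\mu_i).
\end{align*}
The pairs $(\eta_i,\varepsilon_i)$ and $(\zeta_i,\xi_i)$ are adjunctions, and isotopic diagrams are equal. Dots and crossings on $\E$-strands are the mates of $x$ and $\tau$, and we denote them by the same letters. We write $x^r\eta_i$ for the cup $\eta_i$ with $r$ dots, and similarly for the other cups and caps. We put
\[
\sigma_{ij}:=(\E_i\F_j\varepsilon_i)\circ(\E_i\tau\E_i)\circ(\eta_i\F_j\E_i):\F_j\E_i\to\E_i\F_j .
\]
The opposite sideways crossing $\sigma'_{ij}:\E_i\F_j\to\F_j\E_i$ is defined in the same way from $\zeta$ and $\xi$. Both have degree $0$.

The letters $\nu,\kappa,\rho$ always denote words in the $\F_i$. If $\rho=\F_{i_1}\cdots\F_{i_n}$, we put $\rho^\vee=\E_{i_n}\cdots\E_{i_1}$. Nesting cups and caps gives $\eta_\rho:\emp\to\rho^\vee\rho$, $\varepsilon_\rho:\rho\rho^\vee\to\emp$ and $\zeta_\rho:\emp\to\rho\rho^\vee$. The \emph{ordered} words are those of the form $\nu\kappa^\vee$.

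\subsubsection{Relations}
We index the bubbles of the orientation of $\varepsilon_i\circ\zeta_i$, including the fake ones, by a series $B_i(z)=\sum_{k\in\bZ}b_{i,k}z^k$, in the manner of~\cite{BSW}. Thus $b_{i,-1-p}=\varepsilon_i\circ x^p\zeta_i$ for $p\geq0$. In a region labeled $\mu$ we have
\begin{equation}\label{eq:bub}
\deg b_{i,k}=2d_i(\mu_i-k),\qquad b_{i,k}=0\ \text{ for }k>\mu_i,\qquad b_{i,\mu_i}\in\Bbbk^\times .
\end{equation}
With this indexing, the following relations from~\cite{KL3,BHLW,Br} read the same at every weight:
\begin{align}
\sigma_{ij}\circ\sigma'_{ij}&=(-1)^{\delta_{ij}}\E_i\F_j+\delta_{ij}\sum_{r,s\geq0}b_{i,r+s+1}\,x^r\eta_i\circ\xi_ix^s,\label{eq:quad}\\
\sigma_{ii}\circ x^p\zeta_i&=\pm\sum_{r\geq0}b_{i,r-p}\,x^r\eta_i,\label{eq:curl}\\
B_i(z)\,\F_j&=\pm R_{ij}(z,x)\,B_i(z).\label{eq:slide}
\end{align}
In the bubble slide~\eqref{eq:slide} the bubble passes from the left to the right of the strand. Here $R_{ii}=(z-x)^{-2}$ and $R_{ij}=Q_{ij}(z,x)$ for $i\neq j$. These series are expanded in $z^{-1}$ and are invertible. Hence a bubble $b_{i,k}$ in any region is a combination of dots times single bubbles $b_{i,l}$ in any other region.

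Finally, the \emph{inversion relations} say that $\sigma_{ij}$ is invertible for $i\neq j$, and that the following maps are isomorphisms at the weight $\mu$:
\begin{equation}\label{eq:inv}
\begin{aligned}
(\sigma_{ii},\,x^r\eta_i)&:\F_i\E_i\oplus\bigoplus_{0\leq r<\mu_i}\emp\longrightarrow\E_i\F_i &&\text{if }\mu_i\geq0,\\
(\sigma_{ii},\,\varepsilon_ix^r)&:\F_i\E_i\longrightarrow\E_i\F_i\oplus\bigoplus_{0\leq r<-\mu_i}\emp &&\text{if }\mu_i\leq0.
\end{aligned}
\end{equation}

\subsubsection{KLR algebras}
Let $R(\nu,\nu')$ be the span of the diagrams $\nu\to\nu'$ made of dots and crossings. It is an idempotent truncation of a KLR algebra. Define $R(\kappa^\vee,\kappa'^\vee)$ likewise. Let $\cR^-$ and $\cR^+$ be the resulting monoidal categories of finitely generated graded projective modules.

By~\cite{KL1,KL2,R2}, the split Grothendieck ring of $\cR^\pm$ is $U_\bZ^\pm$, and graded simple modules over KLR algebras are absolutely irreducible. We fix sets $\mathbf B^\pm$ of representatives of the indecomposable objects of $\cR^\pm$ up to shift.

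The basis theorem for KLR algebras gives the Mackey formula. It says that $R(\F_i\rho,\F_j\rho')$ is spanned by the elements
\begin{equation}\label{eq:mackey}
x^r\chi\quad(\text{only if }i=j),\qquad (\F_j\chi_1)\circ(\tau\rho'')\circ(\F_i\chi_2),
\end{equation}
where $\chi,\chi_1,\chi_2$ are made of dots and crossings. The mirror statement holds for the rightmost strand.

\subsubsection{Nondegeneracy}
A \emph{pairing} of two words $v,w$ is a perfect matching of their letters. It may join a letter of $v$ to an equal letter of $w$, or an $\E_i$ to an $\F_i$ within the same word. For each pairing $D$ choose a diagram without dots and with the least number of crossings. Its degree in $\Hom_\mu(v,w)$ is an affine function $m_D+\langle h_D,\mu\rangle$, with $(m_D,h_D)\in\bZ\times Y$ independent of the choice.

\begin{thm}[\cite{KL3,We}]\label{thm:nondeg}
The algebra $\End_\mu(\emp)$ is the polynomial ring on the $b_{i,k}$ with $k<\mu_i$. The module $\Hom_\mu(v,w)$ is free over it. A basis consists of the chosen diagrams, with any number of dots at a fixed point of each strand.
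\end{thm}

We put
\[
W(v,w):=\sum_Dq^{m_D}K_{h_D}\prod_{\text{strands of }D}\frac1{1-q_i^2}\ \in\bA[Y],
\]
where $i$ is the label of the strand.

\begin{lem}\label{lem:W}
For all words $v,v'$, and with $a=\langle h_i,\wt v'\rangle$, we have
\[
W(\emp,v\E_i\F_jv')=W(\emp,v\F_j\E_iv')+\delta_{ij}[K_i;a]\,W(\emp,vv').
\]
\end{lem}

\begin{proof}
After substituting $K_h=q^{\langle h,\mu\rangle}$, this follows from Theorem~\ref{thm:nondeg} and the inversion relations. An element of $\bA[Y]$ that vanishes under all these substitutions is zero, by linear independence of characters.
\end{proof}

\section{Uniform morphisms}\label{sec:uniform}

\subsection{Definition}

An \emph{admissible diagram} is a composite of the 2-morphisms $x$, $\tau$, $\eta_i$, $\varepsilon_i$, $\zeta_i$ and $b_{i,k}$. The cap $\xi_i$ is not allowed. The crossings $\sigma_{ij}$, and dots and crossings on $\E$-strands, are admissible.

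An admissible diagram $v\to w$ defines an element of $\Hom_\mu(v,w)$ for each $\mu$. Adding up the degrees of its constituents gives a function $m+\langle h,\mu\rangle$ of $\mu$, and we call $(m,h)\in\bZ\times Y$ its \emph{bidegree}.

\begin{defn}
A family $f\in\prod_{\mu\in X}\Hom_\mu(v,w)$ is \emph{uniform} of bidegree $(m,h)$ if, on every finite set $S\subset X$, it agrees with a linear combination of admissible diagrams of bidegree $(m,h)$. We write $\Hom^{m,h}(v,w)$ for the space of such families, and $\Hom_S^{m,h}(v,w)$ for its image in $\prod_{\mu\in S}\Hom_\mu(v,w)$.
\end{defn}

Thus $\Hom^{m,h}=\varprojlim_S\Hom_S^{m,h}$. Uniform families are stable under both compositions. They are also stable under infinite sums of fixed bidegree that are finite at each weight. We put $\Hom_S=\bigoplus_{m,h}\Hom_S^{m,h}$.

\begin{defn}
The objects of the category $\cA$ are the formal sums $\bigoplus_aq^{m_a}w_a\K_{h_a}$ such that only finitely many pairs $(w_a,h_a)$ occur, and such that $\{a:m_a\leq m\}$ is finite for every $m$. Morphisms are arbitrary matrices whose entry from $q^mv\K_h$ to $q^{m'}w\K_{h'}$ lies in $\Hom^{m-m',h-h'}(v,w)$.
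\end{defn}

The grading of $\Hom_\mu(v,w)$ is bounded below, so each column of such a matrix has finitely many nonzero entries at each weight. Matrices can therefore be multiplied weight by weight, and the product has uniform entries.

Horizontal composition makes $\cA$ an additive monoidal category with unit $\emp$, where
\begin{equation}\label{eq:tensor}
(q^mw\K_h)(q^{m'}w'\K_{h'}):=q^{m+m'+\langle h,\wt w'\rangle}\,ww'\K_{h+h'} .
\end{equation}
One should think of $\K_h$ as the shift by $\langle h,\mu\rangle$ at the weight $\mu$. We write $\K_i^{\pm1}=\K_{\pm d_ih_i}$. Let $\cN\subset\cA$ be the full subcategory of sums in which all words are ordered.

\subsection{The commutator complexes}

For $i\neq j$ let $C_{ij}$ be the two-term complex $\sigma_{ij}:\F_j\E_i\to\E_i\F_j$. For $i=j$ let
\[
C_{ii}:=\Bigl(\ \bigoplus_{p\geq0}q_i^{2p+1}\K_i\xrightarrow{\ (x^p\zeta_i,\ \mp T)\ }\F_i\E_i\oplus\bigoplus_{r\geq0}q_i^{2r+1}\K_i^{-1}\xrightarrow{\ (\sigma_{ii},\ x^r\eta_i)\ }\E_i\F_i\ \Bigr),
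\]
where $T$ is the Toeplitz matrix $T_{rp}=b_{i,r-p}$ and the sign is opposite to the one in~\eqref{eq:curl}. All entries have the required bidegrees, and~\eqref{eq:curl} says that $C_{ii}$ is a complex.

\begin{lem}\label{lem:contr}
At every weight $\mu$, the complex $C_{ij}$ is contractible.
\end{lem}

\begin{proof}
For $i\neq j$ this is the invertibility of $\sigma_{ij}$. Let $i=j$. By~\eqref{eq:bub}, we have $T_{rp}=0$ for $r>p+\mu_i$, and $T_{rp}$ is a nonzero scalar for $r=p+\mu_i$.

If $\mu_i\geq0$, the submatrix of $T$ with rows $r\geq\mu_i$ is triangular and invertible. Gaussian elimination leaves the first map in~\eqref{eq:inv}, which is an isomorphism.

If $\mu_i<0$, the submatrix with columns $p\geq-\mu_i$ is invertible, and the other columns vanish. Gaussian elimination leaves
\[
\bigoplus_{0\leq p<-\mu_i}\emp\xrightarrow{\ x^p\zeta_i\ }\F_i\E_i\xrightarrow{\ \sigma_{ii}\ }\E_i\F_i .
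\]
Identify the middle term using the second map in~\eqref{eq:inv}. The first differential becomes $\bigl(0,(b_{i,-1-r-p})_{r,p}\bigr)$. This square matrix is antitriangular, with nonzero scalars on the antidiagonal. The complex is therefore contractible.
\end{proof}

\subsection{Dimension theorem}

A finite set $S\subset X$ is \emph{pointed} if it contains a weight $\mu^*$ with $\mu_i\leq\mu_i^*$ for all $\mu\in S$ and $i\in I$. Since the $h_i$ are linearly independent, every finite set of weights lies in a pointed one.

On $S$, the bubble $b_{i,k}$ in the rightmost region vanishes for $k>\mu_i^*$. Let $\Pi_S$ be the polynomial ring on symbols $b_{i,k}$ with $k\leq\mu_i^*$, where $b_{i,k}$ has bidegree $(-2d_ik,2d_ih_i)$. We put
\[
\pi_S:=\prod_{i\in I}\prod_{k\leq\mu_i^*}\frac1{1-q_i^{-2k}K_i^2},\qquad
\dim_S(v,w):=\sum_{m,h}\dim\Hom_S^{m,h}(v,w)\,q^mK_h .
\]
The first series is the Hilbert series of $\Pi_S$, and its coefficient at each $K_h$ lies in $\bA$. Inequalities between such series are meant coefficientwise.

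We need two spanning statements, both proved in Appendix~\ref{app:comp}.

\begin{lem}\label{lem:span}
The space $\Hom_S(\emp,\nu\kappa^\vee)$ is spanned, in each bidegree, by the products of the elements $(\chi\kappa^\vee)\circ\zeta_\kappa$, for $\chi\in R(\kappa,\nu)$, with monomials of $\Pi_S$.
\end{lem}

\begin{lem}\label{lem:surj}
For all words $v,v'$, the last map of the complex $\Hom_S(\emp,vC_{ij}v')$ is surjective.
\end{lem}

\begin{thm}\label{thm:dim}
Let $w_0$ be an ordered word and $S$ a finite pointed set of weights. Then
\[
\dim_S(w_0,w)=W(w_0,w)\,\pi_S
\]
for every word $w$. Moreover, the complex $\Hom_S(w_0,vC_{ij}v')$ is exact for all words $v,v'$.
\end{thm}

\begin{proof}
Write $w_0=\nu\kappa^\vee$. Since $\eta$ and $\varepsilon$ are admissible, the assignment $f\mapsto(\nu^\vee f\kappa)\circ(\eta_\nu\eta_\kappa)$ is a bijection
\[
\Hom_{S+\wt\kappa}(w_0,w)\cong\Hom_S(\emp,\nu^\vee w\kappa),
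\]
natural in $w$. On degrees, viewed as functions of $\mu$, it substitutes $\mu+\wt\kappa$ for $\mu$ and adds a fixed affine function. The corresponding bijection of pairings has the same effect on degrees. The substitution takes $\pi_{S+\wt\kappa}$ to $\pi_S$, because the generators of $\Pi_S$ have degrees $2d_i(\mu_i-\mu_i^*+l)$ with $l\geq0$.

We may thus assume that $w_0=\emp$ and $\wt w=0$. Put
\[
\delta(w):=W(\emp,w)\,\pi_S-\dim_S(\emp,w).
\]
We prove that $\delta(w)=0$, together with the exactness statement, by induction on the length of $w$.

\smallskip\noindent\emph{Step 1: $\delta(\nu\kappa^\vee)\geq0$.}
Let $\chi$ run over the standard basis of $R(\kappa,\nu)$. The elements $(\chi\kappa^\vee)\circ\zeta_\kappa$ are then minimal diagrams with dots for the pairings of $(\emp,\nu\kappa^\vee)$. The inequality follows from Lemma~\ref{lem:span}.

\smallskip\noindent\emph{Step 2: $\delta(\kappa^\vee\nu)\leq0$.}
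In the same way, the admissible diagrams $(\kappa^\vee\chi)\circ\eta_\kappa$ are minimal diagrams with dots for the pairings of $(\emp,\kappa^\vee\nu)$. They all have the same $Y$-degree. Consider those of their products with monomials of $\Pi_S$ that have a given bidegree. For each $i$, the monomials involved have the same total degree in the variables $b_{i,k}$. Hence they remain pairwise non-proportional when each $b_{i,\mu_i^*}$ is replaced by a nonzero scalar. By Theorem~\ref{thm:nondeg}, the products are linearly independent at the weight $\mu^*\in S$. This gives the inequality.

\smallskip\noindent\emph{Step 3: $\delta(v\E_i\F_jv')\geq\delta(v\F_j\E_iv')$.}
The first map of the complex $\Hom_S(\emp,vC_{ij}v')$ is injective, because it is injective at each weight by Lemma~\ref{lem:contr}. Its last map is surjective by Lemma~\ref{lem:surj}. By~\eqref{eq:Ka} and~\eqref{eq:tensor}, we obtain
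\[
\dim_S(\emp,v\E_i\F_jv')\leq\dim_S(\emp,v\F_j\E_iv')+\delta_{ij}[K_i;a]\dim_S(\emp,vv'),
\]
with $a=\langle h_i,\wt v'\rangle$. If the right-hand side has finite coefficients, equality holds exactly when the complex is exact. By induction we have $\delta(vv')=0$, and the claim follows from Lemma~\ref{lem:W}.

\smallskip
Now let $\nu$ and $\kappa^\vee$ be the subwords of $w$ formed by its letters $\F$ and by its letters $\E$. A sequence of moves $\F_j\E_i\mapsto\E_i\F_j$ leads from $\nu\kappa^\vee$ to $w$, and from there to $\kappa^\vee\nu$. Steps 1 and 3 show that all dimensions along this sequence are finite. The three steps give
\[
0\leq\delta(\nu\kappa^\vee)\leq\delta(w)\leq\delta(\kappa^\vee\nu)\leq0 .
\]
Hence $\delta$ vanishes on all words of this length. In particular the inequality of Step 3 is an equality, so the complexes are exact.
\end{proof}

\begin{ex}
For $w=\F_i\E_i$ and $w=\E_i\F_i$, the space $\Hom_S(\emp,w)$ is free over $\Pi_S$, on the $x^p\zeta_i$ and on the $x^r\eta_i$ respectively. For $w=\emp$ it is $\Pi_S$. In particular $\End_\cA(\emp)=\Bbbk$, so the projectors $1_\mu$ are not uniform. Note that $b_{i,k}$ takes a nonzero scalar value at the weights with $\mu_i=k$, but is not invertible in $\cA$.
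\end{ex}

\begin{cor}\label{cor:hom}
\leavevmode
\begin{enumerate}
\item For $N\in\cN$ and $A,A'\in\cA$, the complex $\Hom_\cA(N,AC_{ij}A')$ is exact.
\item We have $\Hom^{m,h}(\nu\kappa^\vee,\nu'\kappa'^\vee)=0$ unless $h\in Y_+$. Horizontal composition is an isomorphism
\[
R(\nu,\nu')\otimes R(\kappa^\vee,\kappa'^\vee)\cong\bigoplus_m\Hom^{m,0}(\nu\kappa^\vee,\nu'\kappa'^\vee).
\]
\end{enumerate}
\end{cor}

\begin{proof}
(1) The complex is a product, over the summands of $N$, $A$ and $A'$, of complexes $\varprojlim_S\Hom_S^{m,h}(w_0,vC_{ij}v')$ with $w_0$ ordered. By Theorem~\ref{thm:dim}, each term of this inverse system is exact and finite-dimensional. Indeed, for fixed $S$ and $h$ the $q$-degrees are bounded below, so only finitely many summands of $C_{ii}$ contribute. The limit can be taken along a cofinal sequence of pointed sets, so it is exact.

(2) A pairing of two ordered words has a minimal diagram with one $\varepsilon_i$ for each cap, one $\zeta_i$ for each cup, and crossings only between two $\F$-strands or two $\E$-strands. Hence $h_D$ is the sum of the $d_ih_i$ over the caps and cups. It follows that $W(\nu\kappa^\vee,\nu'\kappa'^\vee)\pi_S$ is supported on $Y_+$. Its coefficient at $h=0$ is the graded dimension of $R(\nu,\nu')\otimes R(\kappa^\vee,\kappa'^\vee)$. Horizontal composition is injective by Theorem~\ref{thm:nondeg}, and we conclude by Theorem~\ref{thm:dim}.
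\end{proof}

\section{A categorification of $U_q(\g)$}\label{sec:cat}

\subsection{The category $\fU$}

We write $\mathcal C^\natural$ for the idempotent completion of a category $\mathcal C$. Let $\cJ\subset K^b(\cA)$ be the smallest thick subcategory containing $AC_{ij}A'$ for all $A,A'\in\cA$ and $i,j\in I$. It is a two-sided tensor ideal, since $\cA$ generates $K^b(\cA)$ as a triangulated category.

\begin{defn}
The \emph{categorified quantum group with formal weights} is
\[
\fU:=\bigl(K^b(\cA)/\cJ\bigr)^\natural .
\]
\end{defn}

The tensor product of $\cA$ makes $\fU$ a monoidal triangulated category. In $\fU$, the map $\sigma_{ij}$ is an isomorphism for $i\neq j$, and the vanishing of $C_{ii}$ gives a distinguished triangle
\begin{equation}\label{eq:triangle}
\F_i\E_i\xrightarrow{\ \sigma_{ii}\ }\E_i\F_i\longrightarrow\cone\Bigl(\bigoplus_{p\geq0}q_i^{2p+1}\K_i\xrightarrow{\ T\ }\bigoplus_{r\geq0}q_i^{2r+1}\K_i^{-1}\Bigr)\longrightarrow .
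\end{equation}
This is the analogue for the quantum group of the commutator relation of~\cite[\S4.1]{LNV}.

\subsection{Normal ordering}

\begin{prop}\label{prop:order}
The inclusion $\cN\subset\cA$ induces an equivalence of triangulated categories $K^b(\cN^\natural)\simeq\fU$.
\end{prop}

\begin{proof}
By Corollary~\ref{cor:hom}(1), there are no nonzero morphisms in $K^b(\cA)$ from a shift of an object of $\cN$ to a generator of $\cJ$. Hence $\Hom(P,J)=0$ for all $P\in K^b(\cN)$ and $J\in\cJ$. Therefore $K^b(\cN)\to K^b(\cA)/\cJ$ is fully faithful, and its essential image is a triangulated subcategory.

We show that this image contains every object $A\in\cA$ that involves a single word $w$. We use induction on the length of $w$, and then on the number of pairs consisting of a letter $\E$ to the left of a letter $\F$.

If $w$ is ordered, there is nothing to prove. Otherwise $w=v\E_i\F_jv'$, and $A=v\E_i\F_jA'$ for an object $A'$ that involves only the word $v'$. The complex $vC_{ij}A'$ is zero in the quotient. Its last term is $A$, and its other terms involve only the words $v\F_j\E_iv'$ and $vv'$. So $A$ lies in the image.

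These objects generate $K^b(\cA)$, so the functor is an equivalence. We conclude by passing to idempotent completions (see \S\ref{sec:idem}).
\end{proof}

\begin{cor}
The monoidal functors $\cR^\pm\to\fU$ are fully faithful.
\end{cor}

\begin{proof}
Combine Proposition~\ref{prop:order} with Corollary~\ref{cor:hom}(2).
\end{proof}

\subsection{Categorification theorem}

For $f=\sum_mf_mq^m\in\bN\pp{q}$ and an object $A$, write $A^{\oplus f}$ for the product of $A$ with $\bigoplus_mq^m\emp^{\oplus f_m}$. The classes of the objects $\emp^{\oplus f}$ are central, and they make $K_0(\fU)$ an $\bA$-algebra.

\begin{prop}\label{prop:indec}
Every object of $\cN^\natural$ is isomorphic to a finite sum
\[
\bigoplus_{P\in\mathbf B^-,\ P'\in\mathbf B^+,\ h\in Y}(PP'\K_h)^{\oplus f_{P,P',h}},
\]
with unique multiplicities $f_{P,P',h}\in\bN\pp{q}$.
\end{prop}

\begin{proof}
Let $\cI$ consist of the morphisms of $\cN$ whose entries of $Y$-degree $0$ vanish. By Corollary~\ref{cor:hom}(2), all entries have $Y$-degree in $Y_+$, and $Y_+\cap-Y_+=\{0\}$. So $\cI$ is an ideal. An object $N$ involves only finitely many $\K_h$, so $\cI(N,N)$ is nilpotent. By \S\ref{sec:idem}, the categories $\cN^\natural$ and $(\cN/\cI)^\natural$ have the same isomorphism classes of objects.

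By Corollary~\ref{cor:hom}(2) again, $\cN/\cI$ is a direct sum of categories indexed by $h$ and by the weights of $\nu$ and of $\kappa$. Each of them consists of locally finite sums of shifts of the standard projective modules over a tensor product of two KLR algebras. Since simple modules are absolutely irreducible, the indecomposable projective modules over this tensor product are the products $P\otimes P'$. Now apply Lemma~\ref{lem:lf}.
\end{proof}

\begin{thm}\label{thm:K0}
There is an isomorphism of $\bA$-algebras
\[
U_\bA\cong K_0(\fU),\qquad E_i\mapsto[\E_i],\quad F_i\mapsto[\F_i],\quad K_h\mapsto[\K_h].
\]
The classes $[PP'\K_h]$, for $P\in\mathbf B^-$, $P'\in\mathbf B^+$ and $h\in Y$, form an $\bA$-basis.
\end{thm}

\begin{proof}
By Proposition~\ref{prop:order}, the group $K_0(\fU)$ is the split Grothendieck group of $\cN^\natural$. By Proposition~\ref{prop:indec}, it is a free $\bA$-module on the classes $[PP'\K_h]$.

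The functors $\cR^\pm\to\fU$ induce ring homomorphisms $U_\bZ^\pm\to K_0(\fU)$, so the Serre relations hold in $K_0(\fU)$. The relations between the $K_h$ and the relations~\eqref{eq:KE} follow from~\eqref{eq:tensor}. Relation~\eqref{eq:EF} follows from the invertibility of $\sigma_{ij}$ for $i\neq j$, and from~\eqref{eq:triangle} and~\eqref{eq:Ka} for $i=j$. We obtain a homomorphism
\[
\Phi:\bQ\pp{q}\otimes_{\bQ(q)}U\longrightarrow\bQ\pp{q}\otimes_\bA K_0(\fU).
\]
The classes of $\mathbf B^\pm$ are bases of $U_\bZ^\pm$. By the triangular decomposition, $\Phi$ takes a basis to a basis, so it is an isomorphism.

The preimage of $K_0(\fU)$ under $\Phi$ is the $\bA$-span of $U_\bZ^-U_\bZ^+K_Y$, and this span lies in $U_\bA$. The preimage is also a subalgebra that contains the generators of $U_\bA$. Hence it equals $U_\bA$.
\end{proof}

\section{Specializations and variants}\label{sec:variants}

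\subsection{Recovering the idempotented 2-category}

Let $\widehat{\mathcal U}1_\mu$ be the idempotent completion of the category of formal sums $\bigoplus_aq^{m_a}w_a1_\mu$, subject to the same finiteness conditions as in $\cA$. Its morphisms are matrices of 2-morphisms of $\Ud$ of the appropriate degrees.

\begin{prop}
For each $\mu\in X$ there is a triangulated functor
\[
\spe_\mu:\fU\to K^b(\widehat{\mathcal U}1_\mu),\qquad q^mw\K_h\mapsto q^{m+\langle h,\mu\rangle}w1_\mu .
\]
If $A'$ has weight $\alpha$, then $\spe_\mu(AA')\cong\spe_{\mu+\alpha}(A)\spe_\mu(A')$. If $w_0$ is ordered, then every element of $\Hom_\mu(w_0,w)$ is a sum of specializations of morphisms $q^mw_0\K_h\to w$.
\end{prop}

\begin{proof}
Taking the component at $\mu$ is an additive functor on $\cA$ with the stated compatibility with products. It kills $\cJ$ by Lemma~\ref{lem:contr}, so it induces $\spe_\mu$.

For the last claim, we may assume that $w_0=\emp$ by taking mates. Lemma~\ref{lem:contr} and the induction in Proposition~\ref{prop:order} reduce it to the case where $w$ is ordered. In that case the basis of Theorem~\ref{thm:nondeg} can be chosen to consist of admissible diagrams.
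\end{proof}

Under $\spe_\mu$, the third term of~\eqref{eq:triangle} becomes a sum of $|\mu_i|$ shifts of $1_\mu$, and the triangle becomes the inversion relation. Thus the functors $\spe_\mu$ play the role of the differentials $d_N$ of~\cite{LNV}.

\subsection{The universal Verma module}

Let $\fU\E$ be the thick subcategory generated by the objects $A\E_i$, for $A\in\fU$ and $i\in I$. It is a left ideal, so $\fU$ acts on the Verdier quotient $\fU/\fU\E$.

\begin{cor}
There is an isomorphism of $U_\bA$-modules
\[
K_0(\fU/\fU\E)\cong U_\bA\Big/\sum_iU_\bA E_i ,
\]
where the right-hand side is the Verma module with formal highest weight.
\end{cor}

\begin{proof}
Let $\cN_+\subset\cN$ consist of the sums whose words all contain a letter $\E$. Proposition~\ref{prop:order} identifies $\fU\E$ with $K^b(\cN_+^\natural)$. By the proof of Proposition~\ref{prop:indec}, the image of its Grothendieck group is spanned by the classes $[PP'\K_h]$ with $P'$ of nonzero weight. This span is $\sum_iU_\bA E_i$, since quantum integers are invertible in $\bA$. The Grothendieck group of a Verdier quotient is the cokernel of the map induced by the inclusion.
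\end{proof}

\begin{rem}\label{rem:integral}
Let $U_\bZ\subset U_\bA$ be Lusztig's integral form, generated over $\bZ[q^{\pm1}]$ by $U^\pm_\bZ$ and the $K_h$. The objects of $\fU$ whose class lies in $U_\bZ$ form a dense monoidal triangulated subcategory. Its Grothendieck ring is $U_\bZ$, by Theorem~\ref{thm:K0} and~\cite[Theorem 2.1]{Th}. This step is formal, and the subcategory is not idempotent complete.
\end{rem}

\appendix

\section{Detailed proofs and computations}\label{app:comp}

All the relations used below hold at every weight and are homogeneous for the bidegree. On a finite set $S$ of weights, every sum of bubbles that occurs is finite.

\subsection{Basic diagrams}

A diagram is \emph{basic} if it is a composite of $x$, $\tau$, $\eta_i$ and $\varepsilon_i$. Let $\Bas(v,w)$ be the span of the basic diagrams $v\to w$.

\begin{lem}\label{lem:basic}
Let $\rho$ be a word in the $\F_i$.
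\begin{enumerate}
\item We have $\Bas(\rho,\emp)=R(\rho,\emp)$.
\item The space $\Bas(\rho,\E_iw)$ consists of the elements $(\E_ig)\circ(\eta_i\rho)$ with $g\in\Bas(\F_i\rho,w)$.
\item The space $\Bas(\rho,\F_iw)$ is spanned by the elements $(\F_ig)\circ\chi$ with $\chi\in R(\rho,\F_i\rho')$ and $g\in\Bas(\rho',w)$.
\end{enumerate}
In particular $\Bas(\rho,\nu)=R(\rho,\nu)$.
\end{lem}

\begin{proof}
Define subspaces $M(\rho,w)\subset\Bas(\rho,w)$ by induction on the length of $w$, using the three formulas with $M$ in place of $\Bas$. They are stable under precomposition with dots and crossings, and $M(\rho,\rho)$ contains the identity. It is enough to show that they are stable under postcomposition with $v\gamma v'$, for $\gamma\in\{x,\tau,\eta_i,\varepsilon_i\}$.

By the recursive definition we may assume that $v=\emp$. There are three cases.
\begin{itemize}
\item If $\gamma$ is $x$ or $\tau$, it commutes with the factor $g$ and is absorbed in $\chi$.
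\item If $\gamma=\eta_i$ and $f\in M(\rho,w)$, then $(\eta_iw)\circ f=(\E_i\F_if)\circ(\eta_i\rho)$, and $\F_if\in M(\F_i\rho,\F_iw)$.
\item If $\gamma=\varepsilon_i$, an element of $M(\rho,\F_i\E_iw)$ is a sum of terms $(\F_i\E_ig)\circ(\F_i\eta_i\rho')\circ\chi$ with $g\in M(\F_i\rho',w)$. By the zigzag relation, $\varepsilon_iw$ takes such a term to $g\circ\chi\in M(\rho,w)$.\qedhere
\end{itemize}
\end{proof}

\begin{lem}\label{lem:basicsurj}
For all words $v,v'$ we have
\[
\Bas(\rho,v\E_i\F_jv')=(v\sigma_{ij}v')\circ\Bas(\rho,v\F_j\E_iv')+\delta_{ij}\sum_{r\geq0}(v\,x^r\eta_i\,v')\circ\Bas(\rho,vv').
\]
\end{lem}

\begin{proof}
By Lemma~\ref{lem:basic} we may remove the letters of $v$ one at a time, so assume that $v=\emp$. The same lemma shows that the left-hand side is spanned by the elements
\[
f=(\E_i\F_jg)\circ(\E_i\chi)\circ(\eta_i\rho),\qquad\chi\in R(\F_i\rho,\F_j\rho'),\quad g\in\Bas(\rho',v').
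\]
We apply~\eqref{eq:mackey} to $\chi$. If $\chi=x^r\chi'$, then $f=(x^r\eta_i\,v')\circ g\circ\chi'$.

Suppose that $\chi=(\F_j\chi_1)\circ(\tau\rho'')\circ(\F_i\chi_2)$. By adjunction, we can write $g\circ\chi_1=(\varepsilon_iv')\circ(\F_ig')$ with $g'\in\Bas(\rho'',\E_iv')$. The definition of $\sigma_{ij}$ then gives $f=(\sigma_{ij}v')\circ(\F_jg')\circ\chi_2$.
\end{proof}

\subsection{Moving the cups to the bottom}

For $f:v\rho\to w\rho$ define the partial trace
\[
\tr_\rho(f):=(w\varepsilon_\rho)\circ(f\rho^\vee)\circ(v\zeta_\rho):v\to w .
\]
We have $\tr_{\rho\rho'}=\tr_\rho\tr_{\rho'}$. By isotopy, we also have
\begin{equation}\label{eq:cyc}
\tr_\rho\bigl((w\psi)\circ f\bigr)=\tr_{\rho'}\bigl(f\circ(v\psi)\bigr)
\end{equation}
for $\psi\in R(\rho',\rho)$ and $f:v\rho\to w\rho'$.

\begin{lem}\label{lem:trace}
The space $\Hom_S(\emp,w)$ is spanned by the products of the elements $\tr_\rho(f)$, for all $\rho$ and all $f\in\Bas(\rho,w\rho)$, with monomials of $\Pi_S$.
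\end{lem}

\begin{proof}
By adjunction, the elements $\tr_\rho(f)$ are the elements $g\circ\zeta_\rho$ with $g\in\Bas(\rho\rho^\vee,w)$. Let $L(w)$ be the span of their products with monomials. The space $L(\emp)$ contains the identity. The spaces $L(w)$ are stable under postcomposition with basic diagrams, and under insertion of a bubble in any region by~\eqref{eq:slide}. It remains to prove that they are stable under insertion of a cup $\zeta_i$.

Isotopy gives
\[
(\tau\E_i)\circ(\F_j\zeta_i)=(\F_i\sigma'_{ij})\circ(\zeta_i\F_j),\qquad
(\F_i\tau)\circ(\zeta_i\E_j)=(\sigma'_{ji}\E_i)\circ(\E_j\zeta_i).
\]
Compose these identities with $\F_i\sigma_{ij}$ and with $\sigma_{ji}\E_i$ respectively, and apply~\eqref{eq:quad}. In the correction terms, the cap $\xi_i$ cancels the cup $\zeta_i$ by a zigzag relation. Hence, modulo basic diagrams with one bubble inserted,
\begin{align}
\zeta_i\F_j&\equiv\pm(\F_i\sigma_{ij})\circ(\tau\E_i)\circ(\F_j\zeta_i),\label{eq:moveF}\\
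\E_j\zeta_i&\equiv\pm(\sigma_{ji}\E_i)\circ(\F_i\tau)\circ(\zeta_i\E_j).\label{eq:moveE}
\end{align}
Thus a cup $\zeta_i$ can be moved to the right across a letter $\F$, or to the left across a letter $\E$, at the cost of a basic diagram above it. The terms that we discard lie in $L$.

Now insert $\zeta_i$ on top of $g\circ\zeta_\rho$, where $g$ is a basic diagram, and let $\gamma$ be the last generator occurring in $g$. The cup commutes with $\gamma$ unless it lies between the two upper endpoints of $\gamma$. In that case $\gamma$ is $\tau$ or some $\eta_j$, so its right upper endpoint is a letter $\F$. By~\eqref{eq:moveF} we move the cup to the right of this letter, and then below $\gamma$.

Repeating this, we bring the cup below $g$, where it is inserted somewhere in the word $\rho\rho^\vee$. Using~\eqref{eq:moveF} or~\eqref{eq:moveE}, we move it to the middle of this word. There it combines with $\zeta_\rho$ to give $\zeta_{\rho\F_i}$.
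\end{proof}

\begin{lem}\label{lem:ptrace}
If $\chi\in R(\kappa\rho,\nu\rho)$, then $\tr_\rho(\chi)$ is a linear combination of elements of $R(\kappa,\nu)$ multiplied by monomials in the bubbles.
\end{lem}

\begin{proof}
By~\eqref{eq:slide} and induction on the length of $\rho$, it is enough to treat $\rho=\F_i$. We use the mirror image of~\eqref{eq:mackey}. The trace of $\chi'x^r$ is $\chi'b_{i,-1-r}$. The trace of $(\chi_1\F_i)\circ(\rho''\tau)\circ(\chi_2\F_i)$ is $\chi_1\circ(\rho''\tr_{\F_i}(\tau))\circ\chi_2$. Finally, the curl $\tr_{\F_i}(\tau)$ is the mate of $\sigma_{ii}\circ\zeta_i$, so it equals $\pm\sum_{r\geq0}x^rb_{i,r}$ by~\eqref{eq:curl}.
\end{proof}

\subsection{Proofs of Section~\ref{sec:uniform}}

\begin{proof}[Proof of Lemma~\ref{lem:span}]
By Lemma~\ref{lem:trace}, it is enough to consider $\tr_\rho(f)$ with $f\in\Bas(\rho,\nu\kappa^\vee\rho)$. By Lemma~\ref{lem:basic}, we may assume that
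\[
f=(\nu\kappa^\vee\psi)\circ(\nu\eta_\kappa\rho')\circ\phi,\qquad\phi\in R(\rho,\nu\rho'),\quad\psi\in R(\kappa\rho',\rho).
\]
Then~\eqref{eq:cyc} gives
\[
\tr_\rho(f)=\tr_{\kappa\rho'}\bigl((\nu\eta_\kappa\rho')\circ\phi\circ\psi\bigr)=\tr_\kappa\bigl((\nu\eta_\kappa)\circ\tr_{\rho'}(\phi\circ\psi)\bigr).
\]
By Lemma~\ref{lem:ptrace}, the inner trace is a combination of elements $\chi\in R(\kappa,\nu)$ multiplied by bubbles. We slide these bubbles to the rightmost region and move the resulting dots into $\chi$. The zigzag relation gives
\[
\tr_\kappa\bigl((\nu\eta_\kappa)\circ\chi\bigr)=(\chi\kappa^\vee)\circ\zeta_\kappa ,
\]
which proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:surj}]
By Lemma~\ref{lem:trace}, it is enough to show that $\tr_\rho(f)$ lies in the image for every $f\in\Bas(\rho,v\E_i\F_jv'\rho)$. Apply Lemma~\ref{lem:basicsurj} to $f$, with $v'\rho$ in place of $v'$. The partial trace commutes with postcomposition by $v\sigma_{ij}v'$ and by $v\,x^r\eta_i\,v'$, and these are the components of the last map of $vC_{ij}v'$.
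\end{proof}

\section{Homological toolbox}\label{app:tool}

\subsection{Idempotent completions}\label{sec:idem}

The idempotent completion of a triangulated category is triangulated, and $K^b(\mathcal C)$ is idempotent complete whenever the additive category $\mathcal C$ is~\cite{BS}. A bounded complex over $\mathcal C^\natural$ is a summand of a bounded complex over $\mathcal C$, obtained by adding complements with zero differential. Hence $K^b(\mathcal C)^\natural\simeq K^b(\mathcal C^\natural)$. The Euler characteristic identifies $K_0(K^b(\mathcal C))$ with the split Grothendieck group of $\mathcal C$.

Let $\cI$ be an ideal of $\mathcal C$ such that $\cI(N,N)$ is nilpotent for every object $N$. Then idempotents lift along $\mathcal C\to\mathcal C/\cI$, and a morphism of $\mathcal C^\natural$ is invertible as soon as its image is. Therefore $\mathcal C^\natural\to(\mathcal C/\cI)^\natural$ is a bijection on isomorphism classes.

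\subsection{Locally finite sums}

\begin{lem}\label{lem:lf}
Let $H$ be a graded $\Bbbk$-algebra whose graded pieces are finite-dimensional and vanish in sufficiently low degrees. Let $M$ be a summand of $H^{\oplus f}$ for some $f\in\bN\pp{q}$. Then $M\cong\bigoplus_PP^{\oplus f_P}$, with unique $f_P\in\bN\pp{q}$, where $P$ runs over the finitely many indecomposable graded projective modules up to shift.
\end{lem}

\begin{proof}
Let $J$ be the graded Jacobson radical. The algebra $H$ is graded semiperfect, $H/J$ is finite-dimensional, and the powers of $J$ lie in arbitrarily high degrees~\cite[\S2]{Kl}. Hence Nakayama's lemma holds for modules that are bounded below.

The semisimple module $M/JM$ is bounded below and has finite-dimensional graded pieces, so it determines multiplicities $f_P\in\bN\pp{q}$. The resulting map $\bigoplus_PP^{\oplus f_P}\to M$ is an isomorphism modulo $J$, hence it is surjective. It splits because $M$ is projective, and its kernel vanishes by Nakayama's lemma.
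\end{proof}

\end{document}
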